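\documentclass[prb,onecolumn]{revtex4-1}
\usepackage{amsmath,amssymb}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\diag}{\operatorname{diag}}
\begin{document}

\title{Exact susceptibility amplitudes of the 1/5-th depleted square lattice\\
and of all doubly periodic planar Ising ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The zero-field susceptibility of the Ising ferromagnet on an arbitrary doubly periodic planar lattice is shown to have the form $C_0^{\pm}|t|^{-7/4}+C_1^{\pm}|t|^{-3/4}+B+o(1)$, where $t=1-T_c/T$ and the sign is that of $t$. All four amplitudes are determined by the spontaneous magnetization and the Kac--Ward determinant. On every lattice $C_0^+/C_0^-=37.69365\ldots$ and $C_1^+/C_0^+=-C_1^-/C_0^-$, and $B$ is the same on both sides of $T_c$. The proof reduces a block Toeplitz symbol to a scalar normal form and does not use $Z$-invariance. For the 1/5-th depleted square lattice the amplitudes are found in closed form for arbitrary couplings $J,J'>0$. At $J=J'$ they are $C_0^+=1.168426$ and $C_1^+=0.043022$. The second value corrects the series estimate $0.036\pm0.001$.
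\begin{description}
\item[PACS numbers] 05.50.+q, 75.10.Hk, 05.70.Jk
\end{description}
\end{abstract}
\maketitle

\section{Introduction\label{sec:intro}}

The free energy of a periodic planar Ising model is given by a single integral, but no such formula is available for its susceptibility. For the square lattice the two divergent terms were obtained by Wu, McCoy, Tracy and Barouch \cite{wmtb}. Au-Yang and Perk extended the calculation to $Z$-invariant lattices \cite{ayp}. They confirmed for that class the extended lattice-lattice scaling hypothesis \cite{guttmann}, which is explained by the nonlinear scaling fields of Aharony and Fisher \cite{af}. Many further terms have been extracted from series for the square, triangular and honeycomb lattices \cite{ongp,cgnp}, and the massive scaling limit has been established on isoradial graphs \cite{cim}.

Much less is known for a general periodic lattice. The critical point was located in Refs.~\onlinecite{li,cdc}. Mahfouf has recently proved conformal covariance of the spin correlations at $T_c$ \cite{mahfouf}. His normalization fixes their decay only as $|x|^{-1/4+o(1)}$, and the sharp asymptotics is left open there.

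A concrete case is the 1/5-th depleted square lattice. Hanks, Datta and Oitmaa \cite{hdo} computed its critical point and estimated the two leading amplitudes from an 18-term series. They asked whether these could be calculated exactly, and found no simple analogue of the square lattice relation $C_1/C_0=\sqrt2K_c/8$. In this article we give the exact calculation, for their lattice and for every other periodic planar ferromagnet.

The Hamiltonian is
\begin{equation}
\mathcal H=-\sum_{\langle a,b\rangle}J_{ab}s_as_b,\qquad J_{ab}>0,\quad s_a=\pm1 .
\end{equation}
The lattice is a connected, locally finite planar graph with bounded faces. It is invariant, with its couplings, under $\mathbb Z^2$, and has $N$ sites per cell. We put $t=1-\beta/\beta_c$, and a label $\pm$ on an amplitude or scaling function is the sign of $t$. Averages are taken in the plus state. For $a,b$ in one cell and $x\in\mathbb Z^2$ let $M_a=\langle s_a\rangle$ and $G_{ab}(x)=\langle s_as_{b+x}\rangle$. The reduced susceptibility is
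\begin{equation}
\chi=\frac1N\sum_{a,b}\sum_x\,[G_{ab}(x)-M_aM_b].
\end{equation}
The Kac--Ward determinant of the cell is an even trigonometric polynomial in the wave vector $(k,q)$. Its expansion
\begin{equation}
P(k,q)=P_0+H_{11}k^2+2H_{12}kq+H_{22}q^2+O(k^4+q^4)
\label{eq:P}
\end{equation}
defines a number $P_0(t)$ and a symmetric matrix $H(t)$.

In the course of the proof we find that $M_a=|t|^{1/8}[m_a+m_a't+O(t^2)]$ for $t<0$, with $m_a>0$. Define $\bar M_a=|t|^{1/8}(m_a+m_a't)$ for \emph{both} signs of $t$, and let $\bar M$ be its mean over the cell. Our main result is
\begin{equation}
\chi=\Gamma_\pm\,N\bar M^2\,\frac{\sqrt{\det H}}{P_0}+B+o(1),\qquad t\to0^\pm ,
\label{eq:main}
\end{equation}
with a single constant $B$. The numbers $\Gamma_\pm$ do not depend on the lattice. They are integrals of the square lattice scaling functions \cite{wmtb,palmer}
\begin{equation}
F_\pm(r)=\sum_{n}\frac1{n!}\int\prod_{j=1}^n\frac{d\theta_j}{2\pi}\,e^{-r\cosh\theta_j}
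\prod_{i<j}\tanh^2\frac{\theta_i-\theta_j}2 ,
\label{eq:F}
\end{equation}
where $n\ge0$ is odd for $F_+$ and even for $F_-$. With $\hat F_+=F_+$ and $\hat F_-=F_--1$, their known values are \cite{wmtb,cgnp}
\begin{equation}
\Gamma_\pm=2\pi\int_0^\infty r\hat F_\pm(r)\,dr,\qquad
\Gamma_+=2\times1.0008152604\ldots,\qquad \Gamma_-=\frac{1.0009603287\ldots}{6\pi}.
\end{equation}
We shall also use the known short-distance law \cite{wmtb,mtw}
\begin{equation}
F_\pm(r)=c_0\,r^{-1/4}[1+O(r\ln r)],\qquad r\to0,
\label{eq:short}
\end{equation}
in which $c_0$ is the same for both signs.

The plan is the following. In Section~\ref{sec:exact} we obtain an exact Fredholm determinant for $G_{ab}$. In Section~\ref{sec:scaling} we expand it near $T_c$ with a summable error. In Section~\ref{sec:analysis} we deduce Eq.~(\ref{eq:main}) and apply it to the depleted lattice. Section~\ref{sec:con} contains our conclusions.

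\section{Exact solution\label{sec:exact}}

Throughout, $|t|$ is small and $c,C$ denote positive constants that depend only on the lattice. A sequence $(u_n)$ is identified with $\sum u_nz^n$, $z=e^{ik}$, and a translation invariant operator with its symbol. A symbol is called real if it is conjugated by $k\to-k$. The transpose $O^T$ of a real operator has the Hermitian adjoint symbol $O^*$.

\subsection{Kac--Ward operator}

We take the following facts from Ref.~\onlinecite{cdc}. The polynomial $P$ is positive for real $(k,q)$, except at $k=q=t=0$. Its high- and low-temperature versions are proportional. Its zero set is a Harnack curve. Also $P_0=(Z_{00}-Z_{10}-Z_{01}-Z_{11})^2$, where $Z_{ij}$ sums the high-temperature graphs of homology class $(i,j)$ modulo 2 on the one-cell torus. The singular points of a Harnack curve are ordinary isolated double points \cite{mr}, so $H(0)$ is positive definite.

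The square root of $P_0$ has a simple zero. Indeed, a high-temperature graph is a uniform even subgraph of a random-cluster configuration \cite{gj}. Hence
\[
\frac{Z_{00}-Z_{10}-Z_{01}-Z_{11}}{Z_{00}+Z_{10}+Z_{01}+Z_{11}}=\pi_0-\frac{\pi_2}2,
\]
where $\pi_j$ is the probability that the cycles of the configuration span a homology space of rank $j$. The right side has a strictly negative $\beta$-derivative by the strict FKG inequality. Thus $P\asymp t^2+k^2+q^2$ on the Brillouin zone.

We work with the low-temperature expansion. Let $\Lambda$ be the Kac--Ward matrix on the oriented dual bonds, with the weights $e^{-2\beta J}$ split symmetrically between rows and columns. After a diagonal change of phases, $\Lambda$ is real and $\cJ\Lambda$ is antisymmetric \cite{cck}. Here $\cJ=-\cJ^T=-\cJ^{-1}$ is bond reversal with signs. For $t\neq0$ define the real antisymmetric operator
\begin{equation}
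\cC=(1+\Lambda)(1-\Lambda)^{-1}\cJ^{-1}.
\end{equation}
Shifting the Fourier contours by $c|t|$ shows that its entries at distance $d$ are $O(t^{-2}e^{-c|t|d})$.

Join the sites $a_1,\dots,a_{2j}$ in pairs by curves, and let $\gamma$ be the set of oriented dual bonds crossed an odd number of times. Then
\begin{equation}
\langle s_{a_1}\cdots s_{a_{2j}}\rangle^2=\det\cC|_{\gamma\times\gamma}.
\label{eq:corr}
\end{equation}
This is the standard Pfaffian formula (compare Ref.~\onlinecite{li}), and we recall why it holds. Inserting the spins reverses the weights on $\gamma$, which multiplies $\det(1-\Lambda)$ by $\det\cC|_{\gamma\times\gamma}$. On a large torus the correlation is a combination of four square roots of such ratios. The coefficients sum to one, and they are bounded because a twist cannot increase a ferromagnetic partition function. Each root is a polynomial in the factor that multiplies the weights on $\gamma$, and equals 1 when that factor is 1. The four roots therefore have a common limit. Finally, the free energy is analytic at $t\ne0$ \cite{cdc}, so all periodic Gibbs states have the same even correlations \cite{lebowitz,li}.

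\subsection{Block Toeplitz determinant}

On the one-cell torus draw a simple closed horizontal curve through all $N$ sites, and let $\ell$ be a lift of it to the plane. Subdivide the dual bonds so that each is crossed at most once by $\ell$ and its vertical translates. This changes neither $P$ nor the correlations.

Assign $+1$ to the dual vertices above $\ell$ and $-1$ to those below. Write the values at the end and at the start of an oriented bond as $h+\kappa$ and $h-\kappa$. Since $\Lambda$ connects consecutive bonds, $\Lambda(h-\kappa)=(h+\kappa)\Lambda$. Multiplying on both sides by $(1-\Lambda)^{-1}$ gives
\begin{equation}
\cC\eta\,\cC=\eta+\cC h-h\,\cC,\qquad \eta=\cJ\kappa .
\label{eq:ward}
\end{equation}
The symmetric matrix $\eta$ is supported on the bonds crossing $\ell$, where $\eta^2=1$ and $h=0$.

Let $X_y(k)$ be the block of $\cC$ with rows on $\ell$ and columns on $\ell+(0,y)$. Put $\phi=X_0$ and $Q=\phi\eta$. Then $X_{-y}=-X_y^T$, and Eq.~(\ref{eq:ward}) gives
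\begin{equation}
Q^2=1,\qquad X_y\eta X_{y'}=(\sgn y+\sgn y')X_{y+y'}\quad\text{for }(y,y')\ne(0,0).
\label{eq:alg}
\end{equation}
For $x=(n,y)$ with $y>0$ define
\[
X=z^nX_y,\qquad \Phi=\begin{pmatrix}\phi&X\\-X^T&\phi\end{pmatrix},\qquad\hat\eta=\diag(\eta,-\eta).
\]
By Eq.~(\ref{eq:alg}), $\Phi^{-1}=\hat\eta\Phi\hat\eta$. Since $\Phi(0)$ is real and antisymmetric, it follows that $\det\Phi=1$.

Let $\pp_a$ project on the bonds crossing $\ell$ to the right of $a$. Let $T_a=\pp_a\phi\,\pp_a$, and let $T(\Phi)$ be the compression of $\Phi$ by $\pp_a\oplus\pp_b$. Widom's theorem \cite{widom} states that the block Toeplitz determinants of a smooth symbol of determinant one converge to $\det T(\Phi)T(\Phi^{-1})$. By Eq.~(\ref{eq:corr}) these determinants are squared correlations of $s_as_{b+x}$ with a distant horizontal translate. The plus state is mixing, so
\begin{equation}
G_{ab}(x)^4=\det\big[(T(\Phi)\hat\eta)^2\big],\qquad\text{and likewise}\qquad M_a^4=\det\big[(T_a\eta)^2\big].
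\label{eq:widom}
\end{equation}
In particular $T_a$ is invertible for $t<0$.

Split $T(\Phi)\hat\eta=Q_d+Q_o$ into its diagonal and off-diagonal blocks. By Eq.~(\ref{eq:alg}), the operators $Q_d^2-1$, $Q_o^2$ and $Q_dQ_o+Q_oQ_d$ are trace class. If $Q_d$ is invertible, put $Y=Q_d^{-1}Q_o$ and $Y'=Q_oQ_d^{-1}$. Then $Y+Y'$ and $Y^2$ are trace class, and $(Q_d+Q_o)^2=(1+Y')Q_d^2(1+Y)$. Now
\[
1+Y=\begin{pmatrix}1&0\\Y_{21}&1\end{pmatrix}
\begin{pmatrix}1&0\\0&1-Y_{21}Y_{12}\end{pmatrix}
\begin{pmatrix}1&Y_{12}\\0&1\end{pmatrix},
\]
and $1+Y'$ factors in the opposite order. After a conjugation the triangular factors combine in pairs into operators of determinant one. Therefore
\begin{equation}
\det\big[(T(\Phi)\hat\eta)^2\big]=\det\big[(T_a\eta)^2\big]\det\big[(T_b\eta)^2\big]
\big[\det(1+T_a^{-1}XT_b^{-1}X^T)\big]^2 .
\label{eq:split}
\end{equation}
The argument also applies after trace class changes of $T_a$ and $T_b$ that make them invertible. We shall use this for $t>0$.

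\subsection{Normal form of the symbol}

By the Weierstrass preparation theorem, near the origin $P$ is a nonvanishing analytic function times $(q-q_0)^2+\omega^2$. Here $q_0$ is odd in $k$, $\omega^2\asymp k^2+t^2$ is even in $k$, and both are real analytic in $(k,t)$. Shifting the $q$ contour past the poles $q_\pm=q_0\pm i\omega$ gives, for $|k|$ below a small constant $k_0$,
\begin{equation}
X_y\eta=\pm2\Pi_\pm e^{iq_\pm y}+O(e^{-c|y|})\quad(\pm y\ge0),\qquad
\Pi_\pm=\pm\frac{\Xi(k,t,\pm\omega)}{\omega}.
\label{eq:res}
\end{equation}
The matrix $\Xi$ and the remainder are analytic. For $|k|\ge k_0$ we have simply $X_y=O(e^{-c|y|})$.

The residues $\Pi_\pm$ come from the adjugate of a singular matrix, so they have rank at most one. They are not zero. Otherwise Eq.~(\ref{eq:ward}), which propagates every entry of $\cC$ through the translates of $\ell$, would show that $(1-\Lambda)^{-1}$ has no pole at $q_\pm$. Letting $|y|\to\infty$ in Eq.~(\ref{eq:alg}) gives
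\[
\Pi_\pm^2=\Pi_\pm,\qquad Q\Pi_\pm=\Pi_\pm Q=\pm\Pi_\pm ,
\]
and antisymmetry gives $\Pi_+^*=\eta\Pi_-\eta$. By Eq.~(\ref{eq:res}) the matrices $\Pi=\Pi_++\Pi_-$, $\omega Q\Pi$ and $Q(1-\Pi)$ are analytic at $k=t=0$. The whole singularity thus lies in the range of the rank two projector $\Pi$, which is $\eta$-orthogonal to its kernel.

Since $Q^*=-\eta Q\eta$, the two eigenspaces of $Q$ are isotropic for $\eta$ and dual to each other. In particular $\eta$ has signature $(1,1)$ on the range of $\Pi$. The Gram--Schmidt process gives a real analytic $\eta$-orthonormal frame of this range. Because $Q\Pi$ is traceless, the corresponding block of $\phi$ is
\[
\frac1\omega\begin{pmatrix}i\lambda_1&\lambda_2\\-\bar\lambda_2&i\lambda_1\end{pmatrix},\qquad
|\lambda_2|^2-\lambda_1^2=\omega^2 .
\]
Here $\lambda_1$ and $\operatorname{Im}\lambda_2$ are analytic and odd in $k$, and $\operatorname{Re}\lambda_2$ is analytic and even. Comparing the $k^2$ terms at $t=0$ shows that $\lambda_1/\operatorname{Im}\lambda_2$ is analytic, even, and of modulus less than one. A hyperbolic rotation of the frame therefore removes $\lambda_1$.

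Now $|\lambda_2|=\omega$, so $\lambda_2$ has a simple zero in $k$. By reality it lies at $k=-i\mu(t)$ with $\mu$ real analytic, and $|\mu|\asymp|t|$. Thus $\lambda_2$ is $1-e^{-\mu}z$ times a nonvanishing function, whose phase we absorb in the first frame vector. Exchanging the two vectors reverses $\mu$, so we may take $\mu>0$ for $t<0$. On the kernel of $\Pi$ we choose analytic dual bases of the two eigenspaces. The result is a real frame $A$ with
\begin{equation}
\phi=A\phi_0A^*,\quad A^*\eta A=\eta_0,\qquad
\phi_0=\begin{pmatrix}0&f\\-\bar f&0\end{pmatrix}\oplus\cdots,\quad
\eta_0=\varsigma\begin{pmatrix}1&0\\0&-1\end{pmatrix}\oplus\cdots,\qquad
f=\frac{1-e^{-\mu}z}{|1-e^{-\mu}z|}.
\label{eq:normal}
\end{equation}
Here $\varsigma=\pm1$, and the dots are blocks of the same form with $f=1$. We leave these constant blocks implicit.

Away from $k=0$, a frame obeying Eq.~(\ref{eq:normal}) is the same as an isomorphism between the $+1$ eigenspaces of $\phi_0\eta_0$ and $Q$. The complex linear group is connected, so $A$ extends over $0\le k\le\pi$ to a frame that is real near $k=\pi$. By reflection it extends to a real symbol on the circle, smooth in $(k,t)$. Inserting a loop in the isomorphism changes the winding number of $\det A$ by any desired even integer.

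\subsection{Reduction to a scalar problem}

Let $\pp$ project on the nonnegative powers of $z$, and let $T_0=\pp\phi_0\pp$. With $V=A^T\pp_a$ we have $T_a=V^T\phi_0V$, which differs from $(\pp V)^TT_0(\pp V)$ by a compact operator. For a real antisymmetric Fredholm operator, the parity of the dimension of the kernel is stable under compact perturbations \cite{as}. For $t<0$ both $T_a$ and $T_0$ are invertible, the latter because $f$ has winding number zero. So the index of $\pp V$ is even. We choose the extension of $A$ to make it zero. The extension depends on $a$, but $A$ is the same for all sites when $|k|<k_0$.

Call a matrix \emph{local} if its entries, with all their $t$-derivatives, decay faster than any power of the row and column indices. The matrix $(1-\pp)V$ is local. Replace each of its columns by its Taylor polynomial of degree 49 at $z=1$, and add the result to $\pp V$. This gives an operator $U$ of index zero. Polynomials divisible by $(1-z)^{50}$ are dense in the range of $\pp$. We can therefore make $U$ invertible near $t=0$ by adding a fixed finite matrix with such columns. Its inverse is again Toeplitz plus local. Hence
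\begin{equation}
V=[\pp+(1-z)^{50}Z]\,U,\qquad T_a=U^T(T_0+W)U,
\label{eq:UW}
\end{equation}
with $Z$ local and $W$ real and antisymmetric.

The derivatives of $f$ of order $j$ in $(k,t)$ are $O((|k|+|t|)^{-j})$. In $W$ the symbol $f$ always comes with a zero of order 50 at $z=1$. So $W$ is twice continuously differentiable \emph{across} $t=0$, and its entries and these derivatives are $O((1+n+n')^{-45})$.

Put $\alpha=e^{-|\mu|}$ and $\psi(z)=(1-\alpha z)^{1/2}$. Then $f=\psi/\bar\psi$ for $t<0$ and $f=-z\bar\psi/\psi$ for $t>0$. We describe an operator $O$ by its kernel $O(z,z')=\sum O_{nn'}z^nz'^{n'}$. A left inverse of $\pp f\pp$ is
\begin{equation}
R_{21}(z,z')=\begin{cases}
\dfrac{\psi(z')}{\psi(z)(1-zz')},&t<0,\\[3mm]
-\dfrac{z'\psi(z)}{\psi(z')(1-zz')}+\dfrac{\nu(z)}{\psi(z')},&t>0,
\end{cases}\qquad \nu=\frac{1-\alpha^2z}{\psi^3}.
\label{eq:R}
\end{equation}
For $t>0$ the vector $1/\psi$ spans the cokernel, so any $\nu$ would give a left inverse. With our choice the second line equals
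\[
\frac{\alpha-z'}{\psi(z)\psi(z')(1-zz')}+\frac{1-\alpha}{\psi(z)^3\psi(z')} .
\]
Expanding coefficient by coefficient, we then find for \emph{both} signs of $t$
\begin{equation}
R_{21}=\frac{(1-z')^{1/2}}{(1-z)^{1/2}(1-zz')}
\Big[1+\frac\mu2\Big(\frac{z'}{1-z'}-\frac z{1-z}\Big)\Big]+O(\mu^2).
\label{eq:match}
\end{equation}
This agreement to first order is what connects the two phases. The coefficients, including those of the remainder divided by $\mu^2$, are $O((1+n+n')^4)$.

Let $R$ be the antisymmetric operator with off-diagonal blocks $R_{21}$ and $-R_{21}^T$, equal to $T_0^{-1}$ on the constant blocks. The decay of $W$ dominates the growth of $R$, so Eq.~(\ref{eq:match}) gives an expansion of $RW$ in trace norm on a polynomially weighted sequence space. Hence
\begin{equation}
\tau_a(t)=\det(1+RW)=\tau_a(0)+\tau_a'(0)\,t+O(t^2),
\label{eq:tau}
\end{equation}
with the same two coefficients on both sides.

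By Eq.~(\ref{eq:normal}), $\eta_0U\eta U^T-1$ is local. So $u_a(t)=|\det(\eta_0U\eta U^T)|$ is smooth and positive. For $t<0$, Szeg\H{o}'s theorem gives $\det[(T_0\eta_0)^2]=(1-\alpha^2)^{1/2}$. Equations (\ref{eq:widom}) and (\ref{eq:UW}) then show that
\begin{equation}
\mathcal M_a^2\equiv u_a\,|\tau_a|\,|1-e^{-2\mu}|^{1/4}
\label{eq:M}
\end{equation}
equals $M_a^2$ when $t<0$.

\subsection{Nonvanishing of the amplitude}

We next show that $\tau_a(0)\ne0$. Let $t<0$ and $\cL=\ln(1/|t|)$. Each operator in Eq.~(\ref{eq:widom}) is 1 minus a product of two Hankel operators. By Eq.~(\ref{eq:normal}), the $j$th Fourier coefficient of $\phi$ is $O(\min(|j|^{-1},j^{-2}|t|^{-1}))$. Its Hankel operators thus have squared Hilbert--Schmidt norm $O(\cL)$. For $|n|\le2y$, those of $X$ have Hilbert--Schmidt norm $O(|t|^{-C}e^{-c|t|y})$. We apply
\[
|\det(1+O_1)-\det(1+O_2)|\le\|O_1-O_2\|_1\,e^{1+\|O_1\|_1+\|O_2\|_1}
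\]
and obtain $G_{ab}\le M_aM_b+t^2$ for $y\ge C\cL/|t|$. Exchanging the sites or the axes covers all directions.

Simon's inequality \cite{simon} states that $\langle s_as_b\rangle\le\sum_j\langle s_as_j\rangle\langle s_js_b\rangle$ when the sites $j$ separate $a$ from $b$. Take them to be the $O(\cL/|t|)$ boundary sites of a box of the above size, and send $b$ to infinity. The $M_a$ are comparable to each other by Griffiths' inequality, so
\[
1\le C\cL|t|^{-1}(M_a^2+t^2).
\]
If $\tau_a(0)$ were zero, Eqs.~(\ref{eq:tau}) and (\ref{eq:M}) would give $M_a^2=O(|t|^{5/4})$, which contradicts this bound. Therefore, for both signs of $t$,
\begin{equation}
\mathcal M_a=|t|^{1/8}[m_a+m_a't+O(t^2)]=\bar M_a[1+O(t^2)],\qquad m_a>0 .
\label{eq:Mexp}
\end{equation}

\subsection{Pair correlation}

We may now define $\hat W=W(1+RW)^{-1}$. It is antisymmetric and equals $\hat W(0)+O(t)$, with entries that decay as a high power of both indices. Put $R_a=U^{-1}(R-R\hat WR)(U^T)^{-1}$. For $t<0$ this is $T_a^{-1}$, and Eq.~(\ref{eq:split}) becomes
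\begin{equation}
G_{ab}=\mathcal M_a\mathcal M_b|\Delta|^{1/2},\qquad \Delta=\det(1+R_aXR_bX^T)\qquad(t<0).
\label{eq:low}
\end{equation}

For $t>0$ the kernel of $T_0$ is spanned by $\xi=(1/\psi,0)$. We have $T_0R=1-\mathbf e\xi^T$ for a vector $\mathbf e$ with $R\mathbf e=0$ and $\xi^T\mathbf e=1$. Replace $T_0$ by $T_0+\varepsilon\mathbf e\mathbf e^T$, whose inverse is $R+\xi\xi^T/\varepsilon$. Since $\xi^T\hat W\xi=0$, this leaves $\tau_a$ unchanged, and the inverse of the modified $T_a$ is
\[
R_a+\xi_a\xi_a^T/\varepsilon,\qquad \xi_a=U^{-1}(\xi-R\hat W\xi).
\]
The Szeg\H{o} factor becomes $\varepsilon^2(1-\alpha^2)^{1/2}$. To see this, note that a rank two determinant shows it to be unchanged when $\mathbf e$ is replaced by the first basis vector. Deleting that coordinate from $T_0$ replaces $f$ by $-\bar\psi/\psi$, to which Szeg\H{o}'s theorem applies. The Schur complement of the deleted coordinate is $\varepsilon$, by antisymmetry.

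Again by antisymmetry, the last determinant in Eq.~(\ref{eq:split}) becomes $\Delta(1+\rho^2/\varepsilon^2)$, with $\rho$ as below. Since $1-\alpha^2=\alpha^2|1-e^{-2\mu}|$, the limit $\varepsilon\to0$ gives
\begin{equation}
G_{ab}=\mathcal M_a\mathcal M_b\,|\alpha\Delta\rho^2|^{1/2},\qquad
\rho=\xi_b^TX^T(1+R_aXR_bX^T)^{-1}\xi_a\qquad(t>0).
\label{eq:high}
\end{equation}
The product $\Delta\rho^2$ is a determinant bordered by $\xi_a$ and $\xi_b$, and is defined even if $\Delta=0$. It is invariant under
\begin{equation}
R_a\to R_a+\xi_a\mathbf h^T-\mathbf h\xi_a^T
\label{eq:gauge}
\end{equation}
for any square summable $\mathbf h$, and likewise for $b$.

\section{Scaling expansion\label{sec:scaling}}

Let $r(x)=(P_0\,x^TH^{-1}x)^{1/2}$. In this section we show that there are fixed vectors $\delta_a\in\mathbb R^2$ such that, for large $|x|$ and uniformly in small $t\neq0$,
\begin{equation}
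G_{ab}(x)-M_aM_b=\bar M_a\bar M_b\,\hat F_\pm\big(r(x+\delta_b-\delta_a)\big)+O(|x|^{-9/4}\ln^7|x|).
\label{eq:scal}
\end{equation}
We first assume $|n|\le2y$ and $|x|\ge|t|^{-1/4}$.

\subsection{Form factors}

By Eqs.~(\ref{eq:res}) and (\ref{eq:normal}), $X=X^0+O(e^{-cy})$, where $X^0$ vanishes for $|k|\ge k_0$ and otherwise
\begin{equation}
X^0=\varsigma D\,A\,\mathbf x_{-\varsigma}\mathbf x_{\varsigma}^*A^*,\qquad
D=e^{i(nk+yq_+)},\qquad \mathbf x_j=\begin{pmatrix}1\\j\bar f\end{pmatrix},\quad j=\pm1 .
\end{equation}
We therefore need the kernel of $\mathbf x_j^TA^TR_aA\mathbf x_j$ for $|k|,|k'|<k_0$. Let $\mathsf a^j_a(k,k')$ be this kernel multiplied by $\bar\psi(z)\bar\psi(z')$ if $t<0$, and by $\psi(z)\psi(z')$ if $t>0$. For $t>0$ we also need $\gamma^j_a=\psi\,\mathbf x_j^TA^T\xi_a$. We drop the index $a$ for the moment.

Write $\varpi=|1-\alpha z|$, and use primes for functions of $k'$. We insert Eqs.~(\ref{eq:UW}) and (\ref{eq:R}). The terms containing $Z$ are $O(k^{50}+k'^{50})$ and are omitted. For $t<0$ we obtain
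\begin{equation}
\mathsf a^j=j\,\frac{\varpi'-\varpi}{1-zz'}+L^T\hat WL',\qquad
L=\Big(\frac{j\psi(\zeta)}{1-z\zeta},\ \frac{-\varpi}{\psi(\zeta)(1-z\zeta)}\Big).
\label{eq:alow}
\end{equation}
Here the vector $L(k)$ is given by its generating function in $\zeta$. For $t>0$ we obtain $\gamma^j=1+\xi^T\hat WL$ and
\begin{equation}
\mathsf a^j=-jzz'\frac{\varpi'-\varpi}{1-zz'}+L^T\hat WL'+\nu_0\gamma^{j\prime}-\nu_0'\gamma^j,\qquad
L=\Big(\frac{j\varpi z\zeta}{\psi(\zeta)(1-z\zeta)},\ \frac{z\psi(\zeta)}{1-z\zeta}-\nu(\zeta)\Big).
\label{eq:ahigh}
\end{equation}
The function $\nu_0=j\psi f\nu$ is bounded, and we remove its terms by Eq.~(\ref{eq:gauge}).

Introduce the rapidity by $k=|\mu|\sinh\theta$ and $E=|\mu|\cosh\theta$. Then $\varpi=\sqrt\alpha\,E\,[1+O(E^2)]$. Let $\mathsf t=\tanh\frac12(\theta'-\theta)$, and write $O_2$ for $O(E^2+E'^2)$. We have
\begin{equation}
\mathsf t\,(k+k')=E'-E,\qquad \mathsf t\,(E+E')=k'-k,
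\label{eq:tanh}
\end{equation}
\[
\frac{\varpi'-\varpi}{1-zz'}=\frac{2i\alpha\sin\frac12(k'-k)}{e^{i(k+k')/2}(\varpi+\varpi')}
=i\sqrt\alpha\,e^{-i(k+k')/2}\,\mathsf t+O_2 .
\]
Define the vectors
\[
\xi^{(0)}=((1-\zeta)^{-1/2},0),\qquad\xi^{(1)}=(\zeta(1-\zeta)^{-3/2},0),\qquad\xi^{(2)}=(0,(1-\zeta)^{-3/2}),
\]
and the real numbers $c_i=\xi^{(0)T}\hat W(0)\xi^{(i)}$ for $i=1,2$. Put $g^j(k)=\exp(ic_2k+jc_1E)$. In the following expansions all coefficients of $L$ grow at most as a fourth power, so they can be paired with $\hat W$.

For $t<0$ we have $L=L_0(t)+ijk\xi^{(1)}-E\xi^{(2)}+O(E^2)$, with $L_0(t)=j\xi^{(0)}+O(t)$. The term $L_0^T\hat WL_0$ vanishes by antisymmetry, so $L^T\hat WL'=ic_1(k'-k)-jc_2(E'-E)+O_2$. By Eq.~(\ref{eq:tanh}),
\begin{equation}
\mathsf a^j=ij\sqrt\alpha\,e^{-i(k+k')/2}g^j(k)g^j(k')\,\mathsf t+O_2\qquad(t<0).
\label{eq:fflow}
\end{equation}

For $t>0$ the second component of $L$ at $k=0$ is $(1-\alpha)^2\zeta/[\psi(\zeta)^3(1-\zeta)]=O(t^2)$. Hence $L=jE\xi^{(1)}+ik\xi^{(2)}+O(E^2)$, and
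\begin{equation}
\gamma^j=g^j+O(E^2),\qquad \mathsf a^j=-ij\sqrt\alpha\,g^j(k)g^j(k')\,\mathsf t+O_2\qquad(t>0).
\label{eq:ffhigh}
\end{equation}
For the last formula we used Eq.~(\ref{eq:gauge}) once more. By Eq.~(\ref{eq:tanh}), a first order symmetric change in the factor multiplying $\mathsf t$ is of that form, up to $O_2$.

\subsection{Error estimates}

With $X^0$ in place of $X$, the quantities $\Delta$ and $\rho$ are built from $\mathsf a_a^{-\varsigma}(-k,-k')$ and $\mathsf a_b^{\varsigma}(k,k')$, from $\gamma_a^{-\varsigma}(-k)$ and $\gamma_b^{\varsigma}(k)$, and from the measure $D\,dk/2\pi\varpi$. The factors $e^{-ik/2}$ of Eq.~(\ref{eq:fflow}) cancel between the two sites. Equation (\ref{eq:P}) gives
\[
q_0=-\frac{H_{12}}{H_{22}}k+O(E^3),\qquad
\omega=\frac{\sqrt{\det H}}{H_{22}}E+O(E^3),\qquad
\mu^2=\frac{P_0H_{22}}{\det H}[1+O(t^2)].
\]
Multiplying $D$ by $g_a^{-\varsigma}(-k)g_b^{\varsigma}(k)$ therefore amounts to replacing $x$ by $x+\delta_b-\delta_a$, up to $O(E^2)$ in the exponent. The real vector $\delta_a$ is linear in the numbers $c_1,c_2$ of site $a$, and is the same in both phases. The product equals
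\[
d(\theta)^2\,e^{O(E^2+yE^3)},\qquad d(\theta)=\exp[-\tfrac12r\cosh(\theta-i\vartheta)].
\]
Here $r=r(x+\delta_b-\delta_a)\asymp|t|y$, and the angle $|\vartheta|$ stays below $\pi/2$ by a fixed amount.

Let $\sK$ have the kernel $d(\theta)\,\mathsf t\,d(\theta')$ on $L^2(\mathbb R,d\theta/2\pi)$. Collecting the constants, we find
\[
\Delta=\det(1-\sK_a\sK_b),\qquad \sqrt\alpha\,|\rho|=|d_b^T(1-\sK_a\sK_b)^{-1}d_a|,
\]
where $\sK_a,\sK_b$ and $d_a,d_b$ are $\sK$ and $d$ with the above errors and the cutoff $|k|<k_0$. For $j\ge0$ we have $\int E^je^{-cyE}d\theta\le C\cL y^{-j}e^{-c'|t|y}$ with some $c'>0$. So, with $\epsilon=y^{-2}e^{-c|t|y}$ and in Hilbert--Schmidt or $L^2$ norm,
\begin{equation}
\|\sK\|\le C\cL,\qquad\|d\|^2\le C\cL,\qquad
\|\sK_a-\sK\|\le C\cL\epsilon,\qquad\|d_a-d\|\le C\cL^{1/2}\epsilon ,
\label{eq:norms}
\end{equation}
and likewise for $b$.

We also need a bound on $(1-\sK^2)^{-1}$. Let $\sK_0$ be $\sK$ at $\vartheta=0$. It is real and antisymmetric, so $1-\sK_0^2\ge1$. Shifting the intermediate contour by $i\vartheta$ writes $\sK^2=B_1B_2$, with $B_2B_1=\sK_0^2$ and $\|B_i\|\le C\cL$. Thus
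\[
(1-\sK^2)^{-1}=1+B_1(1-\sK_0^2)^{-1}B_2
\]
has norm $O(\cL^2)$. The same shift and Schur's identity $\operatorname{Pf}[\tanh\frac12(\theta_i-\theta_j)]=\prod_{i<j}\tanh\frac12(\theta_i-\theta_j)$ give the familiar determinant form of Eq.~(\ref{eq:F}) \cite{palmer},
\[
\det(1-\sK^2)=F_-(r)^2,\qquad d^T(1-\sK^2)^{-1}d=F_+(r)/F_-(r).
\]
Equation (\ref{eq:norms}) and the resolvent identity now yield
\begin{equation}
\Delta=F_-^2[1+O(\cL^4\epsilon)],\qquad \sqrt\alpha\,|\rho|=F_+/F_-+O(\cL^7\epsilon).
\label{eq:est}
\end{equation}

It remains to restore $X-X^0$. Put $Q_\pm=(1\pm Q)/2$. Both $X$ and $X^0$ satisfy $X=Q_+XQ_-^T$, so we may replace $R_a$ by $Q_+^TR_aQ_+$ and $R_b$ by $Q_-^TR_bQ_-$. These operators have trace norm $O(|t|^{-C})$. Indeed $R_a-\pp_a\phi^{-1}\pp_a$ and $[\pp_a,Q]$ have such trace norms, while $Q_\pm^T\phi^{-1}Q_\pm=0$. The resolvent and the vectors $\xi_a,\xi_b$ also have norms $O(|t|^{-C})$. The resulting error is $O(|t|^{-C}e^{-cy})$. Since $y\ge c|t|^{-1/4}$, it is absorbed in Eq.~(\ref{eq:est}).

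By Eqs.~(\ref{eq:F}) and (\ref{eq:short}), $\hat F_\pm(r)\le Cr^{-1/4}e^{-r/2}$. So $|t|^{1/4}F_-\epsilon=O(y^{-9/4})$, and also $\cL=O(\ln|x|)$. Replacing $\mathcal M_a$ by $\bar M_a$ costs $O(|t|^{9/4}\hat F_\pm)=O(y^{-9/4})$. Equations (\ref{eq:low}), (\ref{eq:high}) and (\ref{eq:est}) thus prove Eq.~(\ref{eq:scal}) in the range considered.

\subsection{Short distances}

Let $|n|\le2y$ and $|t|\le t_1\equiv|x|^{-4}$, where $t=0$ is allowed. We have $P_0H^{-1}=t^2[\Sigma+O(t)]$ with $\Sigma$ positive definite. By Eq.~(\ref{eq:short}), throughout this range and for both signs of $t$,
\begin{equation}
\bar M_a\bar M_bF_\pm(r)=S_{ab}(x)[1+O(|x|^{-2})],\qquad
S_{ab}(x)=\frac{c_0m_am_b}{[(x+\delta_b-\delta_a)^T\Sigma\,(x+\delta_b-\delta_a)]^{1/8}} .
\end{equation}
By Griffiths' inequality, $G_{ab}(x)$ lies between its values at $t_1$ and $-t_1$, where Eq.~(\ref{eq:scal}) is already known. Hence Eq.~(\ref{eq:scal}) holds for all $|t|\le t_1$, and at the critical point
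\begin{equation}
G^c_{ab}(x)=S_{ab}(x)+O(|x|^{-9/4}\ln^7|x|).
\label{eq:crit}
\end{equation}

Exchanging $a$ and $b$ covers $y<0$. Exchanging the axes covers $|y|\le2|n|$. This does not affect $\bar M_a$, which is fixed by the magnetization. It does not affect $\delta_b-\delta_a$ either, because Eq.~(\ref{eq:crit}) determines this vector on the overlap of the two cones. The proof of Eq.~(\ref{eq:scal}) is complete.

\section{Susceptibility analysis\label{sec:analysis}}

\subsection{General lattice}

Let $\hat S_{ab}(x)$ be the first term on the right of Eq.~(\ref{eq:scal}), for $x\in\mathbb R^2$. Its integral over the plane is $\bar M_a\bar M_b\Gamma_\pm\sqrt{\det H}/P_0$. With $\square_x$ the unit square centered at $x$, we therefore have
\begin{equation}
\chi-\Gamma_\pm N\bar M^2\frac{\sqrt{\det H}}{P_0}
=\frac1N\sum_{a,b}\sum_x\Big[G_{ab}(x)-M_aM_b-\int_{\square_x}\hat S_{ab}\Big].
\label{eq:sum}
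\end{equation}
By Eq.~(\ref{eq:F}), $\hat F_\pm$ is the Laplace transform of a positive measure, so $|\hat F_\pm^{(j)}(r)|\le Cr^{-j}\hat F_\pm(r/2)$ for $j=1,2$. The second derivatives of $\hat S_{ab}$ are thus $O(|x|^{-9/4})$, uniformly in $t$. The midpoint rule and Eq.~(\ref{eq:scal}) bound the bracket by $C|x|^{-9/4}\ln^7|x|$, which is summable.

By Eq.~(\ref{eq:Mexp}) and monotonicity, the magnetization vanishes at $T_c$. The critical Gibbs state is then unique, and $G_{ab}(x)\to G_{ab}^c(x)$ from both sides. Also $\hat S_{ab}\to S_{ab}$ with the locally integrable bound $CS_{ab}$. Dominated convergence in Eq.~(\ref{eq:sum}) proves Eq.~(\ref{eq:main}), with
\begin{equation}
B=\frac1N\sum_{a,b}\sum_x\Big[G^c_{ab}(x)-\int_{\square_x}S_{ab}\Big].
\end{equation}

The function $\Omega(t)=|t|^{7/4}N\bar M^2\sqrt{\det H}/P_0$ is analytic and positive at $t=0$. Hence $\chi=C_0^\pm|t|^{-7/4}+C_1^\pm|t|^{-3/4}+B+o(1)$, where
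\begin{equation}
C_0^\pm=\Gamma_\pm\,\Omega(0),\qquad C_1^\pm=\pm\Gamma_\pm\,\Omega'(0).
\label{eq:amp}
\end{equation}
As a check, take the square lattice and put $s=\sinh2\beta J$. Then $P_0=(1-s)^2$, $H_{ij}=\frac12s\,\delta_{ij}$ and $M^8=1-s^{-4}$. Equation (\ref{eq:amp}) returns the known ratio $C_1^+/C_0^+=\sqrt2K_c/8$.

\subsection{The 1/5-th depleted lattice}

The cell is a square plaquette with coupling $J$, joined to its four neighbors by links with coupling $J'$. As a graph this is the 4-8 lattice, whose free energy was found by Utiyama \cite{utiyama}. Let $v=\tanh\beta J$ and $u=\tanh\beta J'$. As in Ref.~\onlinecite{hdo}, we place a decoration spin $\sigma$ at the middle of each link, so that a half link has high-temperature weight $\sqrt u$. A cell with no half links occupied, all four, two opposite or two adjacent has the respective weight
\[
w_1=1+v^4,\qquad w_2=2u^2v^2,\qquad w_3=2uv^2,\qquad w_5=uv(1+v^2).
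\]
These satisfy $w_1w_2+w_3^2=2w_5^2$. Define
\begin{equation}
\alpha_1=\frac{w_3-w_2}{w_1+w_3},\qquad \alpha_2=\frac{w_1-w_3}{w_2+w_3}.
\end{equation}

On the one-cell torus $Z_{00}=w_1$, $Z_{10}=Z_{01}=w_3$ and $Z_{11}=w_2$. So $P_0=(w_1-w_2-2w_3)^2$ and $P(\pi,0)=(w_1+w_2)^2$ \cite{cdc}. By symmetry $H$ is a multiple of the identity. Only one link crosses each side of the cell, so $P(k,0)$ is affine in $\cos k$. It follows that
\begin{equation}
\frac{\sqrt{\det H}}{P_0}=\frac{P(\pi,0)-P_0}{4P_0}=\frac{\alpha_2}{(1-\alpha_2)^2},
\end{equation}
and the critical line is $\alpha_2=1$.

The magnetization of this lattice is known \cite{lkc,bc}. We include a short derivation in the present variables. The strip between two horizontal rows of $\sigma$ spins on vertical links is planar. Its boundary correlations are therefore Pfaffians \cite{gbk}, and its transfer matrix is Gaussian in fermions. Summing over paths along the strip gives the transmission amplitude $g_1$ and the pair amplitude $g_2$,
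\[
g_1+ig_2=\frac{w_3}{w_1}+\frac{2w_5^2z}{w_1(w_1-w_3z)}=\frac{w_3+w_2z}{w_1-w_3z}.
\]
On the empty and doubly occupied states of the modes $\pm k$, the transfer matrix is $\left(\begin{smallmatrix}1&g_2\\g_2&g_1^2+g_2^2\end{smallmatrix}\right)$. As in Ref.~\onlinecite{sml}, its leading eigenvector gives the row correlation of $\sigma$ as a Toeplitz determinant. The symbol is the phase of $-z(1-g_1^2-g_2^2+2ig_2)$, and this expression is a positive multiple of $(1-\alpha_1z)(1-\alpha_2z)$. Szeg\H{o}'s theorem and $\langle\sigma\rangle=2\sqrt u\,M/(1+u)$ give
\begin{equation}
M^2=\frac{(1+u)^2}{4u}\big[(1-\alpha_1^2)(1-\alpha_2^2)(1-\alpha_1\alpha_2)^2\big]^{1/4}.
\end{equation}
With $N=4$, Eq.~(\ref{eq:main}) becomes, for all $J,J'>0$,
\begin{equation}
\chi=\Gamma_\pm\frac{(1+u)^2}{u}\,
\frac{\alpha_2(1+\alpha_2)^{1/4}(1-\alpha_1^2)^{1/4}(1-\alpha_1\alpha_2)^{1/2}}{|1-\alpha_2|^{7/4}}+B+o(1).
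\label{eq:dep}
\end{equation}

For $J=J'$ the first term is
\[
2\Gamma_\pm\frac{v(1-v^4)(1+v+v^2-v^3)(1+3v^4)^{1/2}(1+4v^3-v^4)^{1/4}}{(1-v+v^2+v^3)\,|1-4v^3-v^4|^{7/4}}.
\]
It diverges at $v_c=\frac12\big(\sqrt{10+8\sqrt2}-2-\sqrt2\big)=0.6012318$. With $K=\beta J$ this is $K_c=0.6950741$, the critical point of Ref.~\onlinecite{hdo}. Write the divergent part as $A_0^\pm|1-v/v_c|^{-7/4}+A_1^\pm|1-v/v_c|^{-3/4}$. Using $v_c^4+4v_c^3=1$ we find
\begin{align}
A_0^\pm&=\frac{\Gamma_\pm(1+v_c)^{9/2}}{2^{1/4}v_c(3+v_c)^{11/4}},\\
\pm\frac{A_1^\pm}{A_0^\pm}&=\frac{9v_c-2}8+\frac{15}{2(1+v_c)}-\frac1{1-v_c}-\frac{45}{8(3+v_c)}=1.040591\ldots
\end{align}
Since $1-v/v_c=(v_c^{-1}-v_c)K_ct\,[1+v_cK_ct+O(t^2)]$, the amplitudes in the variable $t=1-K/K_c$ are
\begin{align}
C_0^\pm&=A_0^\pm\Big[\frac{v_c}{(1-v_c^2)K_c}\Big]^{7/4},\\
\pm\frac{C_1^\pm}{C_0^\pm}&=\frac{215v_c^3+887v_c^2+6v_c-368}{56}\,K_c=0.036820\ldots
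\label{eq:ratio}
\end{align}

\begin{table}[h]
\caption{\label{tab}Susceptibility amplitudes of the 1/5-th depleted lattice with $J=J'$.}
\begin{ruledtabular}
\begin{tabular}{cccc}
 & Pad\'e estimate \cite{hdo}, $T>T_c$ & Exact, $T>T_c$ & Exact, $T<T_c$\\ \hline
$A_0$ & $0.687\pm0.001$ & 0.686891 & $0.0182230$\\
$A_1$ & $0.708\pm0.001$ & 0.714773 & $-0.0189627$\\
$C_0$ & $1.167\pm0.001$ & 1.168426 & $0.0309980$\\
$C_1$ & $0.036\pm0.001$ & 0.043022 & $-0.0011414$
\end{tabular}
\end{ruledtabular}
\end{table}

The values are compared with the series estimates in Table~\ref{tab}. The leading amplitudes agree closely. The estimate of $A_1$ is low by 1\%, and a near cancellation turns this into 16\% for $C_1$. A possible cause is the constant $B$, which is smaller than the $A_1$ term only by the nonanalytic factor $(1-v/v_c)^{3/4}$.

\section{Conclusion\label{sec:con}}

We have determined both divergent terms of the zero-field susceptibility, above and below $T_c$, for every doubly periodic planar Ising ferromagnet. This includes all Archimedean lattices and all periodic depletions of the square lattice that leave it connected. The coefficient of $\ln|t|$ in the free energy per site is proportional to $P_0/(N\sqrt{\det H})$, up to relative order $t^2$. Equation (\ref{eq:main}) therefore proves the Aharony--Fisher relation between susceptibility, magnetization and free energy through the first correction, with no assumption of $Z$-invariance.

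The reason is visible in Eq.~(\ref{eq:scal}). To first order, the structure of the cell only rescales each spin, displaces it, and changes the metric. The displacements drop out of the sum over sites. At $T_c$ the same estimate gives the pure power law of Eq.~(\ref{eq:crit}), and so excludes the logarithmic corrections left open in Ref.~\onlinecite{mahfouf}.

For the 1/5-th depleted lattice, Eqs.~(\ref{eq:dep})--(\ref{eq:ratio}) answer the question raised in Ref.~\onlinecite{hdo}. The amplitudes are governed by the same Painlev\'e III integrals as on the square lattice. The ratio $C_1/C_0$ is again $K_c$ times an algebraic number, which now lies in the quartic field of $v_c$. We have not evaluated $B$ in closed form, and the term of order $|t|^{1/4}$ would require one more order in the form factors.

\begin{thebibliography}{99}
\bibitem{wmtb} E. Barouch, B. M. McCoy, and T. T. Wu, Phys. Rev. Lett. \textbf{31}, 1409 (1973); T. T. Wu, B. M. McCoy, C. A. Tracy, and E. Barouch, Phys. Rev. B \textbf{13}, 316 (1976).
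\bibitem{ayp} H. Au-Yang and J. H. H. Perk, Physica A \textbf{321}, 81 (2003).
\bibitem{guttmann} A. J. Guttmann, Phys. Rev. B \textbf{9}, 4991 (1974).
\bibitem{af} A. Aharony and M. E. Fisher, Phys. Rev. B \textbf{27}, 4394 (1983).
\bibitem{ongp} W. P. Orrick, B. Nickel, A. J. Guttmann, and J. H. H. Perk, J. Stat. Phys. \textbf{102}, 795 (2001).
\bibitem{cgnp} Y. Chan, A. J. Guttmann, B. G. Nickel, and J. H. H. Perk, J. Stat. Phys. \textbf{145}, 549 (2011).
\bibitem{cim} D. Chelkak, K. Izyurov, and R. Mahfouf, Ann. Probab. \textbf{51}, 840 (2023).
\bibitem{li} Z. Li, Commun. Math. Phys. \textbf{315}, 337 (2012).
\bibitem{cdc} D. Cimasoni and H. Duminil-Copin, Electron. J. Probab. \textbf{18}, no. 44 (2013); arXiv:1209.0951.
\bibitem{mahfouf} R. Mahfouf, arXiv:2510.25019.
\bibitem{hdo} S. Hanks, T. Datta, and J. Oitmaa, Phys. Rev. E \textbf{87}, 062143 (2013). The estimates are quoted from arXiv:1303.3068.
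\bibitem{palmer} J. Palmer, \emph{Planar Ising Correlations} (Birkh\"auser, Boston, 2007).
\bibitem{mtw} B. M. McCoy, C. A. Tracy, and T. T. Wu, J. Math. Phys. \textbf{18}, 1058 (1977); C. A. Tracy, Commun. Math. Phys. \textbf{142}, 297 (1991).
\bibitem{mr} G. Mikhalkin and H. Rullg{\aa}rd, Int. Math. Res. Not. \textbf{2001}, 441 (2001).
\bibitem{gj} G. Grimmett and S. Janson, Electron. J. Combin. \textbf{16}, R46 (2009).
\bibitem{cck} D. Chelkak, D. Cimasoni, and A. Kassel, Ann. Inst. Henri Poincar\'e D \textbf{4}, 309 (2017).
\bibitem{lebowitz} J. L. Lebowitz, J. Stat. Phys. \textbf{16}, 463 (1977).
\bibitem{widom} H. Widom, Adv. Math. \textbf{21}, 1 (1976).
\bibitem{as} M. F. Atiyah and I. M. Singer, Publ. Math. IH\'ES \textbf{37}, 5 (1969).
\bibitem{simon} B. Simon, Commun. Math. Phys. \textbf{77}, 111 (1980).
\bibitem{utiyama} T. Utiyama, Prog. Theor. Phys. \textbf{6}, 907 (1951).
\bibitem{lkc} K. Y. Lin, C. H. Kao, and T. L. Chen, Phys. Lett. A \textbf{121}, 443 (1987).
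\bibitem{bc} R. J. Baxter and T. C. Choy, J. Phys. A \textbf{21}, 2143 (1988).
\bibitem{gbk} J. Groeneveld, R. J. Boel, and P. W. Kasteleyn, Physica A \textbf{93}, 138 (1978).
\bibitem{sml} T. D. Schultz, D. C. Mattis, and E. H. Lieb, Rev. Mod. Phys. \textbf{36}, 856 (1964).
\end{thebibliography}
\end{document}
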